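\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\MM}{\mathbb M}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Dynamical Instability of Smooth Transonic Flows for the Euler and Euler--Poisson Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth steady irrotational flow with a bounded supersonic pocket and a nondegenerate sonic surface is exponentially unstable, both linearly and nonlinearly, in every dimension $n\ge2$. The result covers shock-free flows past profiles and bodies, whose instability was predicted by Kuo in 1951, and Euler--Poisson flows in bounded domains. For an open dense set of directions, a perturbation of size $\eps$ leaves a fixed $C^1$ neighborhood of the flow, or ceases to be classical, by the time $\mu^{-1}\log(1/\eps)$. Here $\mu$ is any positive number below half the rate at which the Mach number decreases at the rear end of the pocket. No symmetry, smallness or spectral condition is imposed. Transonic spiral flows in an annulus, whose supersonic region has no rear end, behave differently. Some of them are linearly stable, and for the Euler system we determine the exact outer radius at which instability sets in.
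\end{abstract}

\begin{center}
\begin{minipage}{5in}
Mathematics Subject Classifications 2020: 35Q31, 35B35, 76H05, 76N10.\\
Key words: Euler--Poisson system, smooth transonic flows, nonlinear instability, wave action, spiral flows.
\end{minipage}
\end{center}

\section{Introduction and main results}

We consider the irrotational isentropic motion of a gas or an electron fluid in a domain $\Omega\subset\R^n$, $n\ge2$:
\begin{equation}\label{EP}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_tu+\nabla\big(\frac12|u|^2+h(\rho)-\Phi\big)=0,\qquad \operatorname{curl}u=0,\\
\Delta\Phi=\lambda(\rho-b(x)).
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the electrostatic potential $\Phi$, and $b$ is the ion density. The pressure is $P=A_0\rho^\gamma$ with $\gamma>1$, the sound speed is $c=\sqrt{P'(\rho)}$, and $h=c^2/(\gamma-1)$ is the enthalpy. For $\lambda>0$, \eqref{EP} is the Euler--Poisson system. For $\lambda=0$ and $\Phi=0$ it is the Euler system.

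Which smooth transonic flows can be observed? Most rigorous work on this question concerns structural stability, that is, persistence under steady changes of the data. Morawetz \cite{Mor} showed that shock-free flows past a profile do not persist under general changes of the profile. On the positive side, Wang and Xin \cite{WX} constructed smooth transonic flows in de Laval nozzles. Weng, Xin and Yuan \cite{WXY} proved the structural stability of transonic spiral flows under planar and axisymmetric perturbations, and Weng and Yang \cite{WY} recently treated three-dimensional perturbations of inward flows. For the Euler--Poisson system, Weng, Yang and Zhang \cite{WYZ} constructed subsonic and transonic spiral flows and proved their structural stability, under axisymmetric perturbations in the transonic case. Their paper is our starting point.

An observable flow must also survive perturbations that depend on time. After the work of Kantrowitz \cite{Kan} on channel flows, Kuo \cite{Kuo} argued that every smooth flow with a local supersonic region is unstable, because compression pulses accumulate where the gas decelerates through the sound speed. His argument rests on an approximate solution near the sonic line, and it became part of the transonic controversy, see \cite{Bers}. It was later objected that in two dimensions wave fronts turn and pass through the supersonic region, and nearly shock-free flows were seen in wind tunnels \cite{NS}. The rigorous time-dependent theory of transonic nozzle flows is largely one-dimensional. It covers standing shocks \cite{Liu,RXX,LRXX} and, very recently, accelerating smooth transitions \cite{OS}.

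The closest multidimensional theorem known to us comes from general relativity, where a supersonic region corresponds to an ergoregion. Following a heuristic argument of Friedman \cite{Fri}, Moschidis \cite{Mos} studied the linear wave equation on stationary asymptotically flat spacetimes with an ergoregion and no horizon. Under a unique continuation condition, he found solutions whose energy exceeds a given power of $\log t$ along a sequence of times. To our knowledge, neither exponential growth nor nonlinear instability has been proved for the flows considered by Kuo.

We now formulate the problem. The domain $\Omega$ is connected and has a smooth compact boundary with outer normal $\nu$. It is either bounded or exterior, and in the exterior case we take $\lambda=0$ and $\Phi=0$. The boundary conditions are
\begin{equation}\label{BC}
\rho u\cdot\nu=m_0(x),\qquad \Phi=\Phi_0(x)\qquad\text{on }\p\Omega .
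\end{equation}
The part of $\p\Omega$ where $m_0=0$ is a solid wall. A \emph{background flow} is a smooth steady solution $(\bar\rho,\bar u,\bar\Phi)$ of \eqref{EP}--\eqref{BC}, bounded with all its derivatives, such that
\[
\inf\bar\rho>0,\qquad |\bar u\cdot\nu|<\bar c\ \text{ on }\p\Omega,\qquad \limsup_{|x|\to\infty}M<1\ \text{ if $\Omega$ is exterior}.
\]
Here $M=|\bar u|/\bar c$ is the Mach number. The flow is \emph{nondegenerate} if $1$ is a regular value of $M$ and of $M|_{\p\Omega}$. A \emph{supersonic pocket} is a connected component of $\{M\ge1\}\subset\overline\Omega$ in a neighborhood of which $\bar u$ is a gradient and $\p\Omega$ is a solid wall. The classical examples are obtained by the hodograph method, see \cite{Bers,Lig}.

The instability is produced at the rear end of a pocket, which we define as follows.

\begin{definition}\label{terminal}
A nonempty compact set $\Sigma\subset\{M=1\}$ is a \emph{terminal sonic set} if
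\[
\kappa:=\min_\Sigma\,(-\bar u\cdot\nabla M)>0,
\]
and if $\Sigma$ has a relatively open neighborhood $U$ in $\overline\Omega$ with the following properties: $U\cap\p\Omega$ is a solid wall, $\bar u=\nabla\varphi$ in $U$, $\varphi=0$ on $\Sigma$, and $M<1$ at every point of $U\setminus\Sigma$ where $\varphi\ge0$.
\end{definition}

\begin{proposition}\label{geom}
\begin{enumerate}
\item[(i)] Every supersonic pocket of a nondegenerate background flow contains a terminal sonic set.
\item[(ii)] For a planar Euler flow, let $x$ be a sonic point on a solid profile at which the profile has positive curvature and $\bar u\cdot\nabla M<0$. Then $\{x\}$ is a terminal sonic set.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By nondegeneracy, $\{M\ge1\}$ is a compact manifold with corners. Hence the pocket $E$ has a neighborhood $U$ that meets no other component, and we may assume that $\bar u=\nabla\varphi$ in $U$ and that $U\cap\p\Omega$ is a solid wall. Normalize $\max_E\varphi=0$ and put $\Sigma=E\cap\{\varphi=0\}$. Then $M<1$ on $\{\varphi\ge0\}\setminus\Sigma$.

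Let $x\in\Sigma$. The streamline from $x$ stays in $U$ for a short time, and $\varphi$ increases strictly along it. Therefore $M(x)=1$ and $\bar u\cdot\nabla M(x)\le0$. Suppose that $\bar u\cdot\nabla M(x)=0$. Choose a vector $\xi$ with $\xi\cdot\nabla M(x)>0$, tangent to $\p\Omega$ if $x\in\p\Omega$. For small $s>0$, both $M$ and $\varphi$ increase along a curve in $\overline\Omega$ that leaves $x$ with velocity $\bar u(x)+s\xi$. This contradicts the maximality of $\varphi(x)$.

(ii) Let $s$ be the arclength from $x$ in the direction of the flow, and let $y\ge0$ be the distance to the profile. Since $\operatorname{curl}\bar u=0$, the derivative $-\p_y\log|\bar u|$ equals the curvature. By Bernoulli's law, $M$ is an increasing function of $|\bar u|$. Hence
\[
\varphi=|\bar u(x)|s+O(s^2+y^2),\qquad M-1=-k_1s-k_2y+O(s^2+y^2)
\]
with $k_1,k_2>0$. Where $\varphi\ge0$, this gives $M-1\le-k_1|s|-k_2y+O(s^2+y^2)$.
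\end{proof}

Our main result, Theorem \ref{main}, is the following.

\begin{quote}
\emph{Every background flow with a terminal sonic set is linearly and nonlinearly unstable, at every exponential rate $\mu<\kappa/2$. The instability occurs for an open dense set of perturbation directions, including smooth compactly supported ones.}
\end{quote}

With Proposition \ref{geom}, this proves Kuo's prediction for all nondegenerate flows with a supersonic pocket, in the energy norm for the linearized problem and in the $C^1$ norm for the nonlinear one. The spiral flows of \cite{WXY,WYZ} escape this mechanism, because their angular velocity makes the potential multivalued on the supersonic region. Theorem \ref{spiral} shows that some of them are in fact linearly stable, and gives the exact threshold for the Euler system.

There are three difficulties. The flow has no symmetry, the growth need not come from an eigenvalue, and the nonlinear terms lose a derivative. We combine two estimates for the perturbation $\psi$ of the velocity potential. The first is a local multiplier inequality at $\Sigma$. It forces $\nabla\psi$ to grow, with errors that involve only the $L^2$ norms of $\psi$ and $\p_t\psi$. The second is a global conservation law for the wave action, valid up to lower order terms, at the regularity $H^{1/2}$. It shows that either there is a growing mode or those errors are negligible. Both estimates tolerate perturbations of the coefficients that are small only in $C^1$, so they apply directly to nonlinear solutions.

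Multipliers of our type go back to Morawetz, see also \cite{Kuz}, and the growth is a time-reversed relative of the red-shift effect \cite{DR}. Conservation of wave action is a classical principle for slowly varying wave trains \cite{BG}. We use it in a way similar to the two-norm inequalities in \cite{KL}. For the passage from a spectral gap to nonlinear instability, compare \cite{FSV}.

Section \ref{sec2} gives the Hamiltonian form of the equations and the estimate for the wave action. Section \ref{sec3} states and proves the instability theorems. Section \ref{sec4} treats the spiral flows.

\section{The Hamiltonian formulation and the wave action}\label{sec2}

Put $\bar e=\bar c^2/\bar\rho$ and $\G=\lambda(-\Delta_D)^{-1}$, where $\Delta_D$ is the Dirichlet Laplacian, and $\G=0$ if $\lambda=0$. Thus $\G\ge0$, and $\G$ maps $(H^1)^*$ boundedly to $H^1$. For a triple of coefficients $A=(a,v,e)$, consider the linear problem for $z=(\psi,\sigma)$:
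\begin{equation}\label{LA}
\begin{cases}
\p_t\psi+v\cdot\nabla\psi+e\sigma+\G\sigma=0,\\
\p_t\sigma+\dv(a\nabla\psi+\sigma v)=0,\\
(a\nabla\psi+\sigma v)\cdot\nu=0\quad\text{on }\p\Omega.
\end{cases}
\end{equation}
For $A=\bar A:=(\bar\rho,\bar u,\bar e)$ this is the linearization of \eqref{EP}--\eqref{BC}, and we write its differential equations as $\p_tz=Lz$. We call $A$ \emph{$\delta$-admissible} on a compact time interval $I$ if $A-\bar A$ has bounded support and $\|A-\bar A\|_{C^1(I\times\overline\Omega)}\le\delta$.

Let $\Lambda=(1-\Delta_N)^{1/2}$, where $\Delta_N$ is the Neumann Laplacian. For $0\le s\le1$, let $\X^s$ be the Hilbert space with norm
\[
\|z\|_s^2=\|\Lambda^s\psi\|_{L^2}^2+\|\Lambda^{s-1}\sigma\|_{L^2}^2 .
\]
These spaces form an interpolation scale, with
\[
\X^1=H^1\times L^2,\qquad \X^{1/2}=H^{1/2}\times(H^{1/2})^*,\qquad \X^0=L^2\times(H^1)^*.
\]
The space $C_c^\infty(\Omega)^2$ is dense in $\X^{1/2}$, see \cite[Chapter 1, Theorem 11.1]{LM}. Define
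\begin{align*}
\omega(z,\tilde z)&=\int_\Omega(\sigma\tilde\psi-\psi\tilde\sigma),\\
H_A(z,\tilde z)&=\int_\Omega a\nabla\psi\cdot\nabla\tilde\psi+v\cdot(\sigma\nabla\tilde\psi+\tilde\sigma\nabla\psi)+e\sigma\tilde\sigma+\tilde\sigma\G\sigma .
\end{align*}
The functional $Jz:=\omega(z,\cdot)\in(\X^1)^*$ has norm $\|z\|_0$. A solution of \eqref{LA} is a function $z\in C(I;\X^1)$ such that
\begin{equation}\label{weak}
\frac{d}{dt}\omega(z,\tilde z)=H_A(z,\tilde z)\qquad\text{for all }\tilde z\in\X^1 .
\end{equation}
The nonlinear problem is an instance of \eqref{LA}.

\begin{lemma}\label{reduce}
Let $(\rho,u)$ be a $C^1$ solution of \eqref{EP}--\eqref{BC} on $[0,T]$ with initial value $(\bar\rho+\sigma_0,\bar u+\nabla\psi_0)$, where $(\psi_0,\sigma_0)$ is supported in a fixed ball. Suppose that $\|(\rho-\bar\rho,u-\bar u)(t)\|_{C^1(\overline\Omega)}\le\delta$ on $[0,T]$, with $\delta$ small. Then $(\rho,u)=(\bar\rho+\sigma,\bar u+\nabla\psi)$, where $z=(\psi,\sigma)$ and $\p_tz$ each solve \eqref{LA} with a $C\delta$-admissible triple. Moreover $\psi\in C^2$ and
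\begin{equation}\label{poly}
\|\p_tz(t)\|_1\le C(1+t)^{n/2}.
\end{equation}
The constants do not depend on $T$.
\end{lemma}

\begin{proof}
Let $B=\frac12|u|^2+h(\rho)-\Phi$. Its background value $\bar B$ is constant. Define $\psi$ by $\p_t\psi=\bar B-B$ and $\psi(0)=\psi_0$. Then $u=\bar u+\nabla\psi$, $\Phi=\bar\Phi-\G\sigma$, and
\begin{equation}\label{NL}
\begin{cases}
\p_t\psi+\bar u\cdot\nabla\psi+\bar e\sigma+\G\sigma+\mathcal Q=0,\\
\p_t\sigma+\dv(\bar\rho\nabla\psi+\sigma\bar u+\sigma\nabla\psi)=0,
\end{cases}
\end{equation}
where $\mathcal Q=\frac12|\nabla\psi|^2+h(\bar\rho+\sigma)-h(\bar\rho)-\bar e\sigma$. Hence $z$ solves \eqref{LA} with
\[
A=\Big(\bar\rho+\frac\sigma2,\ \bar u+\frac{\nabla\psi}2,\ \int_0^1h'(\bar\rho+s\sigma)\,ds\Big).
\]
Differentiating the weak form of \eqref{NL} in $t$ shows that $\p_tz$ solves \eqref{LA} with $A=(\rho,u,h'(\rho))$. By \eqref{NL}, the functions $\p_t\psi$, $\p_t\nabla\psi$ and $\p_t\sigma$ are bounded by $C\delta$. By finite speed of propagation, $z(t)$ is supported in $\{|x|\le C(1+t)\}$. Admissibility and \eqref{poly} follow.
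\end{proof}

The form $H_{\bar A}$ is indefinite when the flow has a supersonic point. In a moving frame it is replaced by a positive form that depends on time. We therefore study
\begin{equation}\label{abs}
\frac{d}{dt}Jz=H(t)z .
\end{equation}
Here $H(t)$, $t\in\R$, is a Lipschitz and piecewise $C^1$ family of inner products on $\X^1$, uniformly equivalent to the given one. We regard $H(t)$ also as a map $\X^1\to(\X^1)^*$.

\begin{lemma}\label{wp}
For every $z(t_0)\in\X^1$, equation \eqref{abs} has a unique solution in $C(\R;\X^1)$. The propagator preserves $\omega$, and its norm on $\X^s$ is at most $Ce^{C|t-t_0|}$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
Identify $\X^1$ with its dual, so that $J$ is bounded, skew-adjoint and injective. Let $P_k$ be the spectral projection of $|J|$ for $[1/k,\infty)$. On the range of $P_k$, the equation $J\dot z_k=P_kHz_k$ is an ordinary differential equation, and $\frac d{dt}H(z_k,z_k)=\dot H(z_k,z_k)$. A weak limit is a weakly continuous solution with
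\begin{equation}\label{en}
H(t)(z(t),z(t))\le e^{C|t-t_0|}H(t_0)(z(t_0),z(t_0)).
\end{equation}
For two such solutions, $\Gamma(t,s)=\omega(z(t),\tilde z(s))$ is locally Lipschitz, and
\begin{equation}\label{two}
(\p_t+\p_s)\Gamma=(H(t)-H(s))(z(t),\tilde z(s))=O(|t-s|).
\end{equation}
Hence $\Gamma(t,t)$ is constant. Since $\tilde z$ can be prescribed at any time, this gives uniqueness and, by duality, the bound in $\X^0$. Now \eqref{en} holds between any two times, so the energy is continuous and $z$ is strongly continuous. Interpolation gives the remaining bounds.
\end{proof}

For an inner product $H$ as above, the operator $J_H=H^{-1}J$ is skew-adjoint with respect to $H$. The \emph{wave action} is
\[
N_H(z)=H(|J_H|z,z).
\]
For a single mode it equals the energy divided by the frequency. We have $H(z,z)\asymp\|z\|_1^2$ and $H(J_Hz,J_Hz)\asymp\|z\|_0^2$. Interpolation therefore gives
\begin{equation}\label{Neq}
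N_H(z)\asymp\|z\|_{1/2}^2,
\end{equation}
with constants depending only on those in $H(z,z)\asymp\|z\|_1^2$.

\begin{lemma}\label{action}
Let $H$ and $H_0$ be two families as in \eqref{abs}, both constant for $t\le0$ and for $t\ge T$. Assume that $H_0$ is smooth on $[0,T]$ and that $\|H-H_0\|_{C^1([0,T])}\le\delta\le1$. Then the solution of \eqref{abs} with $z(0)=z_0$ satisfies
\[
\big|N_{H(T)}(z(T))-N_{H(0)}(z_0)\big|\le C\delta\|z_0\|_{1/2}^2+C\|z_0\|_0\|z_0\|_{1/2},
\]
where $C$ depends only on $T$, $H_0$ and the equivalence constants.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\Gamma(t,s)=\omega(z(t),z(s))$. Fix an even function $\eta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put
\[
I(\theta)=\int\frac{\eta(\tau)}{\tau}\,\Gamma\Big(\theta+\frac\tau2,\theta-\frac\tau2\Big)\,d\tau .
\]
On each half-line where $H$ is constant, $z$ evolves by the orthogonal group $\exp(tJ_H^{-1})$. There
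\[
\Gamma(t,s)=\int_0^\infty x\sin\frac{t-s}{x}\,dm(x),
\]
where $dm$ is the spectral measure of $|J_H|$ associated with $z$. We have $\int\eta(\tau)\tau^{-1}\sin(\tau/x)\,d\tau=\pi+O(x)$. Hence $I$ equals a constant $I_-$ for $\theta\le-1$ and a constant $I_+$ for $\theta\ge T+1$, and
\[
I_-=\pi N_{H(0)}(z_0)+O(\|z_0\|_0^2),\qquad I_+=\pi N_{H(T)}(z(T))+O(\|z_0\|_0^2).
\]

{\bf Step 2.} Put $Z=Jz$, and regard $G(t)=H(t)^{-1}$ as a symmetric form on $(\X^1)^*$. Since $z=G\dot Z$, identity \eqref{two} reads
\[
(\p_t+\p_s)\Gamma=(G(s)-G(t))(\dot Z(t),\dot Z(s)).
\]
Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,T+1]$, and define the compactly supported kernel
\[
K_G(t,s)=\chi\Big(\frac{t+s}2\Big)\eta(t-s)\frac{G(t)-G(s)}{t-s}.
\]
Since $I_+-I_-=\int\chi I'\,d\theta$, we obtain
\begin{equation}\label{kern}
\begin{split}
I_+-I_-&=-\iint K_G(\dot Z(t),\dot Z(s))\,dt\,ds\\
&=\frac12\iint(\p_t\p_sK_G)\big(Z(t)-Z(s),Z(t)-Z(s)\big)\,dt\,ds .
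\end{split}
\end{equation}
If $G$ is smooth, the second equality follows by expanding the last integrand. The two diagonal terms integrate to zero, and the cross term is integrated by parts twice. Next,
\[
\p_t\p_s\frac{G(t)-G(s)}{t-s}=\frac1{(t-s)^2}\Big(\dot G(t)+\dot G(s)-2\,\frac{G(t)-G(s)}{t-s}\Big),
\]
and the first derivatives of the quotient are bounded by $2\|\dot G\|_{L^\infty}|t-s|^{-1}$. Thus
\begin{equation}\label{kb}
\|\p_t\p_sK_G\|\le C\|\dot G\|_{L^\infty}|t-s|^{-2}.
\end{equation}
As $Z$ is Lipschitz, the second equality in \eqref{kern} extends to our $G$ by mollification and dominated convergence.

{\bf Step 3.} On a bounded time interval, the map $z_0\mapsto Z$ is bounded from $\X^0$ to $L^\infty_t((\X^1)^*)$ and from $\X^1$ to $W^{1,\infty}_t((\X^1)^*)$. By interpolation,
\begin{gather}
\iint\frac{\|Z(t)-Z(s)\|^2}{|t-s|^2}\,dt\,ds\le C\|Z\|_{H_t^{1/2}}^2\le C\|z_0\|_{1/2}^2,\label{gag}\\
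\|Z(t)-Z(s)\|^2\le C|t-s|^{1/2}\|z_0\|_0\|z_0\|_{1/2}.\label{hol}
\end{gather}
Write $K_G=K_{G-G_0}+K_{G_0}$, where $G_0=H_0^{-1}$. By \eqref{kb} and \eqref{gag}, the first kernel contributes at most $C\delta\|z_0\|_{1/2}^2$ to \eqref{kern}.

If neither $0$ nor $T$ lies between $t$ and $s$, then $\p_t\p_sK_{G_0}$ is bounded, by smoothness. These pairs contribute at most $C\|z_0\|_0^2$. For the other pairs we use \eqref{kb} and \eqref{hol}. The function $|t-s|^{-3/2}$ is locally integrable on the set of pairs separated by a given point, so they contribute at most $C\|z_0\|_0\|z_0\|_{1/2}$.
\end{proof}

We return to \eqref{LA}. Denote its propagator from time $0$ by $S_A(t)$, and put $S=S_{\bar A}$. Let
\[
\D=\{z\in H^2\times H^1:\ (\bar\rho\nabla\psi+\sigma\bar u)\cdot\nu=0\text{ on }\p\Omega\}.
\]

\begin{proposition}\label{lin}
The group $S(t)$ preserves $\omega$ and $H_{\bar A}$. For $z_0\in\D$ we have $S(t)z_0\in C(\R;\D)\cap C^1(\R;\X^1)$ and $\p_tS(t)z_0=S(t)Lz_0$.

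There is a constant $C_0$ with the following property. For every $T\ge1$ there are $\delta_T>0$ and $C_T$ such that every $\delta_T$-admissible $A$ on $[0,T]$ satisfies
\begin{align}
\|S_A(t)z\|_s&\le C_T\|z\|_s&&(0\le t\le T,\ 0\le s\le1),\label{Pa}\\
\|(S_A(t)-S(t))z\|_{1/2}&\le C_T\|A-\bar A\|_{L^\infty}^{1/2}\|z\|_1&&(0\le t\le T),\label{Pb}\\
\|(S_A(T)-S(T))z\|_{1/2}&\le C_0\|z\|_{1/2}.\label{Pc}
\end{align}
The first two estimates also hold if $A$ is given only on a shorter interval.

Finally, outside the closed unit disc, the spectrum of $S(1)$ on $\X^{1/2}$ consists of isolated eigenvalues of finite multiplicity.
\end{proposition}

The essential point is that $C_0$ does not depend on $T$.

\begin{proof}
{\bf Step 1. The moving frame.} Extend $\nu$ to a collar of $\p\Omega$ and put $u^\flat=\bar u-\chi_0(\bar u\cdot\nu)\nu$. Here $0\le\chi_0\le1$ is a cutoff equal to $1$ on $\p\Omega$. The field $u^\flat$ is tangent to $\p\Omega$, and $\sup|\bar u-u^\flat|/\bar c<1$ if the collar is thin. Let $\Theta_t$ be the flow of $u^\flat$, and set
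\[
\mathcal U_tz=\big(\psi\circ\Theta_t,\ (\sigma\circ\Theta_t)\det D\Theta_t\big).
\]
This group preserves $\omega$ and acts on $\X^1$, hence on every $\X^s$. Its inverse satisfies $\p_t\mathcal U_{-t}z=-(u^\flat\cdot\nabla\psi,\dv(\sigma u^\flat))$ at $t=0$. Testing first with smooth $\tilde z$, we find that \eqref{weak} is equivalent to
\begin{equation}\label{mov}
\frac d{dt}\omega(\mathcal U_tz,\tilde z)=H^\flat(t)(z,\mathcal U_{-t}\tilde z)+\omega(\mathcal U_tRz,\tilde z),
\end{equation}
where $Rz=(-\G\sigma,-\psi)$ and
\[
H^\flat(t)(z,\tilde z)=\int_\Omega a\nabla\psi\cdot\nabla\tilde\psi+(v-u^\flat)\cdot(\sigma\nabla\tilde\psi+\tilde\sigma\nabla\psi)+e\sigma\tilde\sigma+\psi\tilde\psi .
\]
Let $A$ be $\delta$-admissible with $\delta$ small. Since $\bar\rho\bar e=\bar c^2$, we have $H^\flat(t)(z,z)\asymp\|z\|_1^2$, with constants independent of $T$.

Put $H(t)=H^\flat(t)(\mathcal U_{-t}\cdot,\mathcal U_{-t}\cdot)$ on $[0,T]$, and extend it by constants. After the substitution $x=\Theta_t(y)$, its coefficients are those of $H^\flat$, composed with $\Theta_t$ and multiplied by smooth Jacobian factors. Thus the family $H_0$ that corresponds to $\bar A$ is smooth on $[0,T]$, and $\|H-H_0\|_{C^1([0,T])}\le C_T\delta$.

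Without its last term, \eqref{mov} is equation \eqref{abs} for $\mathcal U_tz$. Let $S_A^\flat$ be the resulting propagator for $z$. The operator $R$ is bounded from $\X^0$ to $\X^1$. Lemma \ref{wp} and Duhamel's formula therefore give existence, uniqueness, \eqref{Pa}, and
\begin{equation}\label{duh}
\|(S_A(T)-S_A^\flat(T))z\|_1\le C_T\|z\|_0 .
\end{equation}

For $A=\bar A$, \eqref{mov} is a second order hyperbolic equation with smooth coefficients, elliptic spatial part and conormal boundary condition. Its source $\mathcal U_tRz$ belongs to $C^1(\R;\X^1)$. The assertion about $z_0\in\D$ is the classical regularity theorem for compatible data in $H^2\times H^1$, obtained by differentiating in $t$ and using elliptic regularity; see \cite{Ika}.

{\bf Step 2. Comparison of solutions.} If $z$ and $\tilde z$ solve \eqref{LA} with coefficients $A$ and $\bar A$, then
\[
\frac d{dt}\omega(z,\tilde z)=(H_A-H_{\bar A})(z,\tilde z).
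\]
By duality, $\|(S_A(t)-S(t))z\|_0\le C_T\|A-\bar A\|_{L^\infty}\|z\|_1$. Interpolation with \eqref{Pa} gives \eqref{Pb}. For $A=\bar A$, the identity shows that $S$ preserves $\omega$. Hence $S$ preserves $H_{\bar A}(z,z)=\omega(\p_tz,z)$ on $\D$, and on $\X^1$ by density.

{\bf Step 3. Proof of \eqref{Pc}.} Since $\mathcal U_T$ preserves $\omega$, we have $N_{H(T)}(\mathcal U_Tz)=N_{H^\flat(T)}(z)$. Apply \eqref{Neq} to $H^\flat(0)$ and $H^\flat(T)$, and use Lemma \ref{action} and \eqref{duh}. For small $\delta_T$ we obtain
\[
\|S_A(T)z\|_{1/2}\le C_1\|z\|_{1/2}+C_T\|z\|_0,
\]
with $C_1$ independent of $T$. Let $P$ be the spectral projection of $\Lambda$ for $[1,\ell]$, acting on both components. Then
\[
\|(1-P)z\|_0\le\ell^{-1/2}\|z\|_{1/2},\qquad\|Pz\|_1\le\ell^{1/2}\|z\|_{1/2}.
\]
Fix $\ell$ so large that $S_A(T)(1-P)$ and $S(T)(1-P)$ have norm at most $C_1+1$ on $\X^{1/2}$. By \eqref{Pb}, the norm of $(S_A(T)-S(T))P$ is at most $1$ after we decrease $\delta_T$. This gives \eqref{Pc} with $C_0=2C_1+3$.

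{\bf Step 4. The essential spectrum.} It suffices to show that $S(T)$ is a compact operator plus an operator of norm at most $CT$ on $\X^{1/2}$. The essential spectral radius of $S(1)$ is then at most $1$. If $\Omega$ is bounded, $P$ has finite rank and Step 3 gives the claim.

If $\Omega$ is exterior, let $\chi_r(x)=\chi(x/r)$, where $\chi\in C_c^\infty(\{|x|<2\})$ equals $1$ on the unit ball. Write
\[
S(T)=S(T)P\chi_r+S(T)(1-P)\chi_r+S(T)(1-\chi_r).
\]
The first operator is compact by Rellich's theorem. The second is bounded independently of $T$ and of $r\ge1$. For the third, take $r$ large depending on $T$. A solution with data supported in $\{|x|\ge r/4\}$ then stays in the uniformly subsonic region for $|t|\le T$. There the conserved form $H_{\bar A}$ is equivalent to $\|(\sigma,\nabla\psi)\|_{L^2}^2$, which also controls $\p_t\psi$ in $L^2$. Hence $S(T)(1-\chi_r)$ and $S(-T)(1-\chi_{r/4})$ have norm at most $CT$ on $\X^1$. By finite speed of propagation,
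\[
\omega\big(S(T)(1-\chi_r)z,\tilde z\big)=\omega\big(z,(1-\chi_r)S(-T)(1-\chi_{r/4})\tilde z\big).
\]
So $S(T)(1-\chi_r)$ has norm at most $CT$ on $\X^0$ as well, and therefore on $\X^{1/2}$.
\end{proof}

We call a background flow \emph{linearly stable} if all solutions of the linearized problem satisfy
\[
\|(\sigma,\nabla\psi)(t)\|_{L^2}\le C\|(\sigma,\nabla\psi)(0)\|_{L^2}\qquad\text{for all }t.
\]
Every subsonic background flow is linearly stable, because $H_{\bar A}(z,z)$ is then equivalent to $\|(\sigma,\nabla\psi)\|_{L^2}^2$. This is the time-dependent counterpart of the coercive structure used in \cite{BDX,WYZ}.

\section{Dynamical instability of smooth transonic flows}\label{sec3}

\subsection{Main Theorems}

A \emph{perturbation in the direction} $z_0\in\D$ is a family $(\psi_0^\eps,\sigma_0^\eps)\in C^2(\overline\Omega)\times C^1(\overline\Omega)$, supported in a fixed ball, such that $\eps^{-1}(\psi_0^\eps,\sigma_0^\eps)\to z_0$ in $H^2\times H^1$ as $\eps\to0$. The basic example is $\eps z_0$ with $z_0\in C_c^\infty(\Omega)^2$. We prescribe
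\begin{equation}\label{IC}
(\rho,u)|_{t=0}=(\bar\rho+\sigma_0^\eps,\ \bar u+\nabla\psi_0^\eps).
\end{equation}

\begin{theorem}\label{main}
Let a background flow have a terminal sonic set, and let $0<\mu<\kappa/2$. Then there are a constant $\delta_0>0$ and a closed linear subspace $\N\subset\D$, not containing $C_c^\infty(\Omega)^2$, such that the following holds for every $z_0\in\D\setminus\N$.
\begin{enumerate}
\item[(i)] The solution of the linearized problem satisfies
\[
\lim_{t\to\infty}e^{-\mu t}\|S(t)z_0\|_{H^1\times L^2}=\infty .
\]
\item[(ii)] For every perturbation in the direction $z_0$ and all sufficiently small $\eps$, the problem \eqref{EP}, \eqref{BC}, \eqref{IC} has no $C^1$ solution such that
\begin{equation}\label{stay}
\|(\rho-\bar\rho,u-\bar u)(t)\|_{C^1(\overline\Omega)}\le\delta_0\qquad\text{for }0\le t\le T_\eps:=\frac1\mu\log\frac1\eps .
\end{equation}
\end{enumerate}
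\end{theorem}

The set $\D\setminus\N$ is open and dense. Since $\|\p_t\psi\|_{L^2}\le C\|(\sigma,\nabla\psi)\|_{L^2}$, part (i) implies that $\|(\sigma,\nabla\psi)(t)\|_{L^2}$ is not $O(e^{\mu t})$.

A \emph{growing mode} is a nonzero complex $z\in\X^{1/2}$ such that $S(t)z=e^{\zeta t}z$ with $\operatorname{Re}\zeta>0$. The next theorem makes no assumption on the sonic set.

\begin{theorem}\label{mode}
If a background flow has a growing mode, then the conclusions of Theorem \ref{main} hold for every $0<\mu<\operatorname{Re}\zeta$.
\end{theorem}

\begin{corollary}\label{body}
Consider a nondegenerate background flow for the Euler system past a solid body.
\begin{enumerate}
\item[(i)] If $n\ge3$ and $\Omega$ is simply connected, the flow is linearly stable if and only if it is subsonic. Otherwise the conclusions of Theorem \ref{main} hold.
\item[(ii)] If $n=2$, these conclusions hold whenever the flow has a supersonic pocket. They also hold, for any circulation, if the profile has positive curvature and carries both subsonic and supersonic points.
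\end{enumerate}
\end{corollary}

\begin{proof}
In (i), every component of $\{M\ge1\}$ is a pocket. In the last case of (ii), the downstream end of a supersonic arc of the profile satisfies $\bar u\cdot\nabla M<0$. In all cases Proposition \ref{geom} provides a terminal sonic set.
\end{proof}

\begin{remark}
For the Euler system with solid walls, the data $\eps z_0$ with $z_0\in C_c^\infty(\Omega)^2$ are small in every $C^k$ and satisfy all compatibility conditions, so a smooth solution exists locally in time \cite{Sch}. By the time $T_\eps$ it either stops being $C^1$ or deviates from the background by $\delta_0$. For comparison, small irrotational perturbations of a gas at rest in the plane stay smooth for a time of order $\eps^{-2}$ \cite{Sid}. For $\lambda>0$, the $o(\eps)$ freedom in the data leaves room for compatibility conditions.

If $m_0=0$, a $C^1$ solution of the full Euler or Euler--Poisson system with isentropic irrotational data remains isentropic and irrotational. The theorems then prove instability for the full systems as well.
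\end{remark}

\subsection{The proof of Theorem \ref{mode}}\label{modeproof}

We begin with an observation used in both proofs. Suppose that along a sequence $\eps\to0$ there are solutions satisfying \eqref{stay}, with $\delta_0$ small. Let $z^\eps$ be given by Lemma \ref{reduce}, and put $w^\eps=(\sigma^\eps,\nabla\psi^\eps)$. On a bounded time interval, $\|z^\eps\|_1=O(\eps)$ by \eqref{Pa}. As $\nabla w^\eps$ is bounded, it follows that $w^\eps\to0$ uniformly there. By \eqref{NL},
\[
\|\p_tz^\eps(0)-Lz^\eps(0)\|_1\le C\|w^\eps(0)\|_{L^\infty}\|w^\eps(0)\|_{H^1}=o(\eps).
\]
Applying \eqref{Pa} and \eqref{Pb} on successive unit intervals, we obtain for each fixed $t$
\begin{equation}\label{conv}
\eps^{-1}z^\eps(t)\to S(t)z_0,\qquad\eps^{-1}\p_tz^\eps(t)\to S(t)Lz_0,
\end{equation}
strongly in $\X^{1/2}$ and weakly in $\X^1$.

Now assume that the spectral radius of $S(1)$ on $\X^{1/2}$ exceeds $e^\mu$, as it does in Theorem \ref{mode}. In the rest of this subsection all norms are those of $\X^{1/2}$. Let $\Pi$ be the Riesz projection for the part of the spectrum of modulus greater than $e^\mu$. It is real and nonzero, it commutes with $S(t)$, and it has finite rank by Proposition \ref{lin}. Hence there are $\mu<\mu_1<\mu_2$ such that
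\[
\|S(t)(1-\Pi)y\|\le Ce^{\mu_1t}\|(1-\Pi)y\|,\qquad\|S(t)\Pi y\|\ge C^{-1}e^{\mu_2t}\|\Pi y\|\qquad(t\ge0).
\]
Put $\N=\D\cap\ker\Pi$. This closed subspace does not contain $C_c^\infty(\Omega)^2$, which is dense in $\X^{1/2}$. Assertion (i) follows from the second inequality.

Consider the cone $\mathcal C=\{y:\|(1-\Pi)y\|\le\|\Pi y\|\}$. If $y\in\mathcal C$ and $A$ is $\delta_T$-admissible, \eqref{Pc} gives
\begin{align*}
\|\Pi S_A(T)y\|&\ge(C^{-1}e^{\mu_2T}-C)\|\Pi y\|,\\
\|(1-\Pi)S_A(T)y\|&\le(Ce^{\mu_1T}+C)\|\Pi y\|,
\end{align*}
with $C\ge1$ independent of $T$. Fix $T$ so that the first factor exceeds the second. Then $S_A(T)$ maps $\mathcal C$ into itself and multiplies $\|\Pi y\|$ by at least $e^{\mu_1T}$. Choose $\delta_0$ so that the triples in Lemma \ref{reduce} are $\delta_T$-admissible.

Let $z_0\notin\N$, and suppose that \eqref{stay} holds along a sequence $\eps\to0$. The function $S(t)\Pi z_0$ is not constant, so $\Pi Lz_0\neq0$. Therefore $S(k_0T)Lz_0$ lies in the interior of $\mathcal C$ for some integer $k_0$. By \eqref{conv}, so does $\eps^{-1}\p_tz^\eps(k_0T)$ for small $\eps$. Since $\p_tz^\eps$ solves \eqref{LA}, iteration gives
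\[
\|\Pi\p_tz^\eps(kT)\|\ge c\,\eps e^{\mu_1kT}\qquad(k_0T\le kT\le T_\eps).
\]
For the largest such $k$, the right side is at least $c\,\eps^{1-\mu_1/\mu}$. By \eqref{poly}, the left side is $O(|\log\eps|^{n/2})$. This contradiction proves (ii).\qed

\subsection{The proof of Theorem \ref{main}}

By Subsection \ref{modeproof}, we may assume that the spectral radius of $S(1)$ on $\X^{1/2}$ is at most $e^\mu$. Fix $\mu<\mu_1<\mu_2<\kappa/2$. Let $\Sigma$, $U$, $\varphi$ be as in Definition \ref{terminal}, with $U$ bounded and $\bar u\ne0$ on $\overline U$. Put
\[
\tau=\frac{\bar u}{|\bar u|},\qquad Y=\frac{\bar u}{|\bar u|^2},\qquad\MM=\bar\rho I-\frac{\bar u\otimes\bar u}{\bar e}=\bar\rho\,(I-M^2\tau\otimes\tau).
\]
For a function $\psi(t,x)$ define
\[
\varsigma=-\frac{\p_t\psi+\bar u\cdot\nabla\psi}{\bar e},\qquad F=\bar\rho\nabla\psi+\varsigma\bar u,\qquad\mathcal R=\p_t\varsigma+\dv F .
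\]

\begin{lemma}\label{mult}
There are $f,\beta\in C_c^2(U)$, with $f\ge0$ and $f>0$ on $\Sigma$, and constants $c,C>0$ with the following property. Let $\psi\in C_tH^2\cap C_t^1H^1\cap C_t^2L^2$ satisfy $\p_\nu\psi=0$ on $U\cap\p\Omega$. Then
\[
V=\int_U\varsigma\,(\beta\psi-fY\cdot\nabla\psi),\qquad W=\int_Uf|\nabla\psi|^2
\]
satisfy
\begin{gather}
V'\ge2\mu_2V+cW-C\int_U\big(\psi^2+(\p_t\psi)^2+f\mathcal R^2\big),\label{V1}\\
|V|\le CW+C\int_U\big(\psi^2+(\p_t\psi)^2\big).\label{V2}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1. The identity.} Let $X=fY$, and put
\[
\mathfrak h=\tfrac12\bar\rho|\nabla\psi|^2+\varsigma\,\bar u\cdot\nabla\psi+\tfrac12\bar e\varsigma^2,\qquad
\mathfrak l=\mathfrak h+\varsigma\p_t\psi=\tfrac12\big(\bar\rho|\nabla\psi|^2-\bar e\varsigma^2\big).
\]
Let $\mathfrak h_X$ be obtained from $\mathfrak h$ by applying $X\cdot\nabla$ to the coefficients $\bar\rho,\bar u,\bar e$ only. Then
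\[
X\cdot\nabla\mathfrak h=\mathfrak h_X+F\cdot(X\cdot\nabla)\nabla\psi-\p_t\psi\,X\cdot\nabla\varsigma .
\]
Both $X$ and $F$ are tangent to $U\cap\p\Omega$, so integration by parts produces no boundary terms. Using $\p_t\varsigma=\mathcal R-\dv F$, we get
\begin{equation}\label{id}
\begin{split}
V'=\int_U\Big[&\mathfrak h_X+(\dv X+2\beta)\,\mathfrak l-\big((F\cdot\nabla)X\big)\cdot\nabla\psi\\
&+\psi F\cdot\nabla\beta+\mathcal R\,(\beta\psi-X\cdot\nabla\psi)\Big].
\end{split}
\end{equation}
Substitute $\varsigma=-\bar u\cdot\nabla\psi/\bar e-\p_t\psi/\bar e$. Up to terms containing $\p_t\psi$, we have
\[
F=\MM\nabla\psi,\qquad \mathfrak l=\tfrac12\MM\nabla\psi\cdot\nabla\psi,\qquad \mathfrak h_X=\tfrac12\big((X\cdot\nabla)\MM\big)\nabla\psi\cdot\nabla\psi .
\]
The part of the integrand of $V'-2\mu_2V$ that is quadratic in $\xi=\nabla\psi$ is therefore
\[
Q(\xi)=Q_X(\xi)+\beta\,\MM\xi\cdot\xi-2\mu_2f\bar e^{-1}(\tau\cdot\xi)^2,
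\]
where
\[
Q_X(\xi)=\tfrac12\big((X\cdot\nabla)\MM\big)\xi\cdot\xi+\tfrac12(\dv X)\,\MM\xi\cdot\xi-\big((\MM\xi\cdot\nabla)X\big)\cdot\xi .
\]
We shall choose $f$ and $\beta$ so that
\begin{equation}\label{goal}
Q(\xi)\ge2cf|\xi|^2,\qquad|\nabla f|+|\beta|+|\nabla\beta|\le Cf^{1/2}.
\end{equation}
All the remaining terms are then bounded by
\[
C\big(f^{1/2}|\nabla\psi|+|\psi|+|\p_t\psi|\big)\big(|\psi|+|\p_t\psi|+f^{1/2}|\mathcal R|\big).
\]
Thus \eqref{V1} and \eqref{V2} follow from \eqref{goal} by Young's inequality.

{\bf Step 2. Positivity near $\Sigma$.} On $\Sigma$ the matrix $\MM$ is nonnegative, with kernel $\R\tau$. Hence, on $\Sigma$,
\[
Q_Y(\tau)=\tfrac12Y\cdot\nabla(\MM\tau\cdot\tau)=\tfrac12Y\cdot\nabla\big(\bar\rho(1-M^2)\big)=-\frac{\bar u\cdot\nabla M}{\bar e}\ge\frac\kappa{\bar e}>\frac{2\mu_2}{\bar e}.
\]
So the form $Q_Y(\xi)-2\mu_2\bar e^{-1}(\tau\cdot\xi)^2$ is positive on the kernel of $\MM$. By compactness, there are $k_1,c>0$ such that
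\begin{equation}\label{fin}
Q_Y(\xi)-2\mu_2\bar e^{-1}(\tau\cdot\xi)^2+k_1\MM\xi\cdot\xi\ge2c|\xi|^2
\end{equation}
in a neighborhood $U_1\subset U$ of $\Sigma$.

{\bf Step 3. The weights.} Take $\chi\in C_c^\infty(U_1)$ with $0\le\chi\le1$ and $\chi=1$ near $\Sigma$. By Definition \ref{terminal} and compactness, there is $d>0$ such that
\[
M\le1-d\qquad\text{on }\operatorname{supp}\nabla\chi\cap\{\varphi\ge-d\}.
\]
Let $\vartheta\ge0$ be smooth, equal to $1$ on $(-\infty,1-d]$ and to $0$ on $[1,\infty)$. With $f_0=(\varphi+d)_+^8$ and $f_1=8(\varphi+d)_+^7$, set
\[
f=\chi^8f_0,\qquad\beta=k_1f+\tfrac12\chi^8f_1+k_2\vartheta(M)\chi^7f_0 .
\]
The second condition in \eqref{goal} holds. To check the first, use
\[
Q_{fY}(\xi)=fQ_Y(\xi)+\tfrac12(Y\cdot\nabla f)\,\MM\xi\cdot\xi-(\MM\xi\cdot\nabla f)(Y\cdot\xi)
\]
and $\nabla f=\chi^8f_1\bar u+8\chi^7f_0\nabla\chi$. The terms of $Q$ fall into three groups.

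The terms with the factor $f$ sum to $f$ times the left side of \eqref{fin}. The terms with the factor $\chi^8f_1$ sum to
\[
\chi^8f_1\big(\MM\xi\cdot\xi-(\MM\xi\cdot\tau)(\tau\cdot\xi)\big)=\chi^8f_1\,\bar\rho\,\big(|\xi|^2-(\tau\cdot\xi)^2\big)\ge0 .
\]
The other terms sum to at least
\[
\chi^7f_0\big(k_2\vartheta(M)\,\MM\xi\cdot\xi-C|\nabla\chi||\xi|^2\big).
\]
We have $\vartheta(M)\MM\ge0$ everywhere, and $\vartheta(M)\MM\ge d\bar\rho I$ where $f_0\nabla\chi\ne0$. So the last group is nonnegative for large $k_2$, and \eqref{goal} follows.
\end{proof}

The next lemma provides data for which $V$ is large compared with the error terms.

\begin{lemma}\label{packet}
There are $z_s\in C_c^\infty(\Omega)^2$ such that, as $s\to0$, $\|z_s\|_{1/2}+\|Lz_s\|_{1/2}\to0$, while the value $V(0)$ for the solution $S(t)z_s$ tends to a positive limit.
\end{lemma}

\begin{proof}
Fix $x_*\in\Sigma$. Choose balls $B(x_s,s^2)\subset\Omega$ with $|x_s-x_*|\le Cs^2$, and a nonzero $\chi\in C_c^\infty(B(0,1))$. Put $\chi_s=s^{-n}\chi((x-x_s)/s^2)$ and
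\[
\psi_s=s^3\chi_s\cos(\varphi/s^3),\qquad\sigma_s=-\bar u\cdot\nabla\psi_s/\bar e .
\]
Then $Lz_s=(-\G\sigma_s,-\dv(\MM\nabla\psi_s))$.

Call $b_s$ an amplitude if it is supported in $B(x_s,s^2)$ and $|\nabla^jb_s|\le C_js^{-n-2j}$ for all $j$. Since $Y\cdot\nabla\varphi=1$,
\[
e^{i\varphi/s^3}b_s=-is^3\dv\big(e^{i\varphi/s^3}b_sY\big)+is\,e^{i\varphi/s^3}\,s^2\dv(b_sY),
\]
and $s^2\dv(b_sY)$ is again an amplitude. Using this three times, we see that $e^{i\varphi/s^3}b_s$ is $O(s^3)$ in $(H^1)^*$. It is $O(1)$ in $L^2$, hence $O(s^{3/2})$ in $(H^{1/2})^*$. This applies to $\sigma_s$. Also $\psi_s$ is $O(s^3)$ in $L^2$ and $O(1)$ in $H^1$. Thus $\|z_s\|_{1/2}=O(s^{3/2})$ and $\|\G\sigma_s\|_{H^1}=O(s^3)$.

Next, $\dv(\MM\nabla\psi_s)$ is the real part of
\[
e^{i\varphi/s^3}\Big[-s^{-3}(\MM\bar u\cdot\bar u)\chi_s+2i\,\MM\bar u\cdot\nabla\chi_s+i\chi_s\dv(\MM\bar u)+s^3\dv(\MM\nabla\chi_s)\Big].
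\]
On the ball, $\MM\bar u=\bar\rho(1-M^2)\bar u=O(s^2)$. So the bracket is $s^{-1}$ times an amplitude, and $\|Lz_s\|_{1/2}=O(s^{1/2})$.

Finally, at $t=0$ we have $\varsigma=\sigma_s+\G\sigma_s/\bar e$, and $\nabla\psi_s=-\bar u\chi_s\sin(\varphi/s^3)+O(s)$ in $L^2$. Therefore
\[
V(0)=\int f\bar e^{-1}(\tau\cdot\nabla\psi_s)^2+o(1)\longrightarrow\tfrac12f(x_*)\bar\rho(x_*)\int\chi^2>0 .\qedhere
\]
\end{proof}

We complete the proof of Theorem \ref{main} in three steps.

{\bf Step 1. A monotone quantity.} By the assumption on the spectral radius, we can fix $T\ge1$ with
\[
\|S(T)\|_{\X^{1/2}\to\X^{1/2}}+C_0\le e^{\mu_1T}.
\]
Let $z$ be either a linear solution with data in $\D$, or a nonlinear solution satisfying \eqref{stay}. Take $\delta_0$ so small that the triples in Lemma \ref{reduce} are $\delta_T$-admissible. Apply \eqref{Pc} to $z$ and $\p_tz$ on successive intervals of length $T$, and \eqref{Pa} on the remaining interval. This gives
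\begin{equation}\label{slow}
\|z(t)\|_{1/2}^2+\|\p_tz(t)\|_{1/2}^2\le Ce^{2\mu_1t}E_0,\qquad E_0:=\|z(0)\|_{1/2}^2+\|\p_tz(0)\|_{1/2}^2 .
\end{equation}

On a solid wall the boundary condition is $\p_\nu\psi=0$ in both cases, so Lemma \ref{mult} applies. Put $g=\G\sigma$. By \eqref{NL}, $\varsigma=\sigma+(g+\mathcal Q)/\bar e$, and
\[
\mathcal R=\p_t\frac{g+\mathcal Q}{\bar e}+\dv\Big(\frac{g+\mathcal Q}{\bar e}\,\bar u-\sigma\nabla\psi\Big).
\]
In the linear case the terms $\mathcal Q$ and $\sigma\nabla\psi$ are absent. In the nonlinear case $(\sigma,\nabla\psi)$ and its first derivatives in $t$ and $x$ are $O(\delta_0)$. Moreover $|\sigma|\le C(|\nabla\psi|+|\p_t\psi|+|g|)$. Hence
\[
|\mathcal R|\le C\delta_0|\nabla\psi|+C\big(|\p_t\psi|+|g|+|\nabla g|+|\p_tg|\big).
\]
The functions $\psi$, $\p_t\psi$, $g$, $\nabla g$ and $\p_tg$ are bounded in $L^2$ by $C(\|z\|_0+\|\p_tz\|_0)$. We decrease $\delta_0$ so that $C\delta_0^2W$ is absorbed in \eqref{V1}. With \eqref{slow}, we obtain
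\[
V'\ge2\mu_2V+c_1W-C_2e^{2\mu_1t}E_0
\]
with $c_1>0$. Define
\[
\widetilde V(t)=V(t)-\frac{C_2}{2(\mu_2-\mu_1)}e^{2\mu_1t}E_0 .
\]
Then
\begin{equation}\label{mono}
\big(e^{-2\mu_2t}\widetilde V\big)'\ge c_1e^{-2\mu_2t}W .
\end{equation}

{\bf Step 2. The linear problem.} For the solutions $S(t)z_0$, define
\[
\N=\Big\{z_0\in\D:\ \int_0^\infty e^{-2\mu_2t}W(t)\,dt<\infty\Big\}.
\]
This is a linear subspace, since $W$ is a nonnegative quadratic form. If $\widetilde V(t)\le0$ for all $t\ge0$, then $z_0\in\N$ by \eqref{mono}.

If $\widetilde V(t_0)>0$ for some $t_0\ge0$, then $V(t)\ge ce^{2\mu_2t}$ for $t\ge t_0$. By \eqref{V2} and \eqref{slow}, it follows that $W(t)\ge ce^{2\mu_2t}$ for large $t$. In this case $z_0\notin\N$, and assertion (i) holds.

Consequently $\N=\{z_0:\widetilde V(t)\le0\text{ for all }t\ge0\}$, which is closed in $\D$. The data of Lemma \ref{packet} have $\widetilde V(0)>0$ for small $s$, so $\N$ does not contain $C_c^\infty(\Omega)^2$.

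{\bf Step 3. The nonlinear problem.} Suppose that \eqref{stay} holds along a sequence $\eps\to0$ for a perturbation in the direction $z_0$. We have $|\widetilde V^\eps(0)|\le C\eps^2$. By \eqref{poly} and \eqref{V2}, also $\widetilde V^\eps(T_\eps)\le C(1+T_\eps)^{n+2}$. Integrating \eqref{mono} gives
\[
c_1\int_0^{T_\eps}e^{-2\mu_2t}W^\eps(t)\,dt\le C\eps^{2\mu_2/\mu}(1+T_\eps)^{n+2}+C\eps^2\le C\eps^2 .
\]
Divide by $\eps^2$ and let $\eps\to0$. By \eqref{conv}, weak lower semicontinuity and Fatou's lemma, the solution $S(t)z_0$ satisfies $\int_0^\infty e^{-2\mu_2t}W\,dt<\infty$. Thus $z_0\in\N$. This proves (ii).\qed

\begin{remark}
Suppose that the flow has no growing mode. Then the spectral radius of $S(1)$ is at most $1$, and for small $\delta_0$ the estimate \eqref{slow} holds with $\mu/2$ in place of $\mu_1$. As long as $t\le T_\eps$ and the $C^1$ bound holds, we get $\|z(t)\|_{1/2}\le C\eps^{1/2}$. By interpolation, $(\rho-\bar\rho,u-\bar u)$ tends to zero uniformly on this time interval. The solution can therefore leave the $C^1$ neighborhood only by steepening, while its amplitude is still small. This is consistent with the observation of nearly shock-free flows \cite{NS}.

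We do not prove that the steepening ends in a shock. Degenerate sonic points and rotational background flows are also not covered.
\end{remark}

\section{The dynamical stability of smooth transonic spiral flows}\label{sec4}

Let $\Omega=\{r_0<|x|<r_1\}\subset\R^2$, and consider a radially symmetric background flow
\[
\bar u=U_1(r)\mathbf e_r+U_2(r)\mathbf e_\theta,\qquad r\bar\rho U_1=m_1,\qquad rU_2=m_2>0,\qquad|U_1|<\bar c .
\]
These are the cross sections of the cylindrical flows in \cite{WXY,WYZ}. Put $s=(\bar c^2-U_1^2)^{1/2}$ and
\[
D(r,\alpha)=(\alpha r-U_2)^2-s^2 .
\]
For real $\alpha$ we have $D=|\bar u-\alpha r\mathbf e_\theta|^2-\bar c^2$. Thus $D<0$ means that the flow is subsonic in the frame rotating with angular velocity $\alpha$.

\begin{theorem}\label{spiral}
\begin{enumerate}
\item[(i)] Let $\lambda\ge0$. If $D(\cdot,\alpha)<0$ on $[r_0,r_1]$ for some $\alpha\in\R$, then the flow is linearly stable.
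\item[(ii)] For the Euler system, let $M(r_0)>1$ and $\alpha_0=(U_2-s)(r_0)/r_0$. The flow extends to $[r_0,\infty)$, and $D(\cdot,\alpha_0)$ has exactly one zero $r_*>r_0$. If $r_1<r_*$, the flow is linearly stable. For all $r_1$ in an open dense subset of $(r_*,\infty)$ it has a growing mode, and it is nonlinearly unstable in the sense of Theorem \ref{mode}.
\end{enumerate}
\end{theorem}

The mechanism in (ii) is a resonance between sound waves of opposite energy on the two sides of a corotation radius. It is known from the formal and numerical study of vortices and accretion tori \cite{BM,PP,OCC}.

\begin{proof}
(i) For data in $\D$, $\p_\theta z$ is a solution together with $z$. Hence $\omega(z,\p_\theta z)=2\int\sigma\p_\theta\psi$ is conserved, and by density this holds for all data. Therefore
\[
H_{\bar A}(z,z)-2\alpha\int\sigma\p_\theta\psi=\int\bar\rho|\nabla\psi|^2+2\sigma(\bar u-\alpha r\mathbf e_\theta)\cdot\nabla\psi+\bar e\sigma^2+\sigma\G\sigma
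\]
is conserved. It is equivalent to $\|(\sigma,\nabla\psi)\|_{L^2}^2$ when $D<0$.

(ii) {\bf Step 1. The threshold.} Bernoulli's law gives
\[
r^2=\frac{m_1^2\bar\rho^{-2}+m_2^2}{2(\bar B-h)},\qquad D=\alpha^2r^2-2\alpha m_2+2\bar B-(\gamma+1)h .
\]
Since $\bar\rho$ is a constant times $h^{1/(\gamma-1)}$, the first expression is a strictly log-convex function of $h\in(0,\bar B)$. Its increasing branch is the one on which $|U_1|<\bar c$. So the flow extends analytically to $[r_0,\infty)$, $h$ is strictly concave in $r^2$, and $D$ is strictly convex in $r^2$.

For $\alpha>0$ put $r_\alpha=(m_2/\alpha)^{1/2}$. When $r_\alpha>r_0$ we have $D(r_\alpha,\alpha)<0$. Also $D\to\infty$ as $r\to\infty$, and $\p_\alpha D=2(\alpha r^2-m_2)$ has the sign of $r-r_\alpha$. Now $\alpha_0>0$, $r_{\alpha_0}>r_0$ and $D(r_0,\alpha_0)=0$, so there is exactly one further zero $r_*$. If $r_1<r_*$ and $\alpha$ is slightly larger than $\alpha_0$, then $D<0$ at $r_0$ and $r_1$. By convexity, part (i) applies.

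{\bf Step 2. The mode equation.} For an integer $m\ge1$ and $\alpha\in\mathbb C$, substitute
\[
\psi=y(r)\exp\Big(im(\theta-\alpha t)+im\int_{r_0}^r\frac{U_1(U_2/r'-\alpha)}{s^2}\,dr'\Big)
\]
and $\sigma=-(\p_t\psi+\bar u\cdot\nabla\psi)/\bar e$. The linearized problem becomes
\begin{equation}\label{ode}
(py')'+m^2qy=0,\qquad p=\frac{r\bar\rho s^2}{\bar c^2},\qquad q=\frac{\bar\rho D(r,\alpha)}{rs^2},
\end{equation}
with $y'(r_0)=y'(r_1)=0$. Let $y(r,\alpha)$ be the solution with $y(r_0)=1$ and $y'(r_0)=0$. A zero of the entire function $y'(r_1,\cdot)$ with $\operatorname{Im}\alpha>0$ gives a growing mode. This function does not vanish for large imaginary $\alpha$, since then $\operatorname{Re}q<0$. By Hurwitz's theorem, the set of $r_1$ for which such a zero exists is open. It remains to find such an $r_1$ in any interval $[r',r'']\subset(r_*,\infty)$.

For real $\alpha$ write $y=R\cos\phi$ and $py'=-mR\sin\phi$, with $\phi(r_0)=0$. Then
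\begin{equation}\label{pru}
\p_r\phi=m\Big(\frac{\sin^2\phi}p+q\cos^2\phi\Big),\qquad\p_\alpha\phi=\frac m{R^2}\int_{r_0}^r\p_\alpha q\;y^2 .
\end{equation}
Sturm comparison on short subintervals gives, locally uniformly as $m\to\infty$,
\begin{equation}\label{weyl}
\phi(r,\alpha)=m\Psi(r,\alpha)+o(m),\qquad\Psi(r,\alpha)=\int_{r_0}^r(q_+/p)^{1/2}.
\end{equation}

Let $I$ be a short compact interval slightly below $\alpha_0$. For $\alpha\in I$, $q$ is negative exactly on an interval $(r_-(\alpha),r_+(\alpha))$, where $r_0<r_-<r_\alpha<r_+<r'$. Shrinking $I$, we may assume $\max_I\Psi(r',\cdot)<\min_I\Psi(r'',\cdot)$. By \eqref{pru}, $\p_r\phi>0$ on $[r',r'']$. Hence for large $m$ there are an integer $j$ and a real analytic function $\hat r:I\to(r',r'')$ with $\phi(\hat r(\alpha),\alpha)=j\pi$. In particular,
\begin{equation}\label{curve}
y'(\hat r(\alpha),\alpha)=0 .
\end{equation}

{\bf Step 3. The function $\hat r$ is not monotone.} The quantity $\Psi(r_-(\alpha),\alpha)=\Psi(r_+(\alpha),\alpha)$ is strictly decreasing on $I$. By \eqref{weyl} and continuity, for large $m$ there are $\alpha_\pm\in I$ with
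\[
y(r_+(\alpha_+),\alpha_+)=0,\qquad y(r_-(\alpha_-),\alpha_-)=0 .
\]
On a bounded interval where $q\ge0$, the radius $R$ changes at most by a factor $e^{o(m)}$. Indeed, for every $\eta>0$ the function $E=(py')^2+m^2(pq+\eta^2)y^2$ satisfies $|E'|\le C(\eta m+\eta^{-2})E$ there.

Take $\alpha=\alpha_+$. Since $q\le0$ on $[r_-,r_+]$ and $y(r_+)=0$, both $|y|$ and $|py'|$ increase as $r$ decreases from $r_+$ to $r_-$. On compact subintervals of $(r_-,r_+)$, the sum $|y|+|py'|/m$ increases at an exponential rate of order $m$. It follows that $|y|\ge e^{cm}R(r_\alpha)$ on a subinterval of $(r_-,r_\alpha)$ of fixed length and at a fixed distance from $r_\alpha$. On the other hand, $|y|\le e^{o(m)}R(r_\alpha)$ on $[r_\alpha,r'']$. As $\p_\alpha q$ has the sign of $r-r_\alpha$, \eqref{pru} gives $\p_\alpha\phi<0$ on $[r',r'']$.

For $\alpha=\alpha_-$ the two sides of $r_\alpha$ exchange roles, and $\p_\alpha\phi>0$ on $[r',r'']$. Therefore $\hat r'=-\p_\alpha\phi/\p_r\phi$ takes both signs, and it vanishes at some interior point $\alpha_*$ of $I$.

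Near $\alpha_*$, the function $\hat r$ extends to a nonconstant holomorphic function with a critical point, and \eqref{curve} continues to hold. Such a function takes real values at nonreal points arbitrarily close to $\alpha_*$. By conjugation we may choose such a point with $\operatorname{Im}\alpha>0$. For $r_1=\hat r(\alpha)\in(r',r'')$, identity \eqref{curve} gives a growing mode.
\end{proof}

\begin{remark}
Both alternatives occur among the transonic Euler--Poisson flows of \cite[Proposition 1.2]{WYZ}, under the boundary conditions \eqref{BC}. For an Euler flow with $M(r_0)$ close to $1$, the sonic radius is less than $r_*$. So there are stable and unstable Euler flows that are transonic in the annulus.

Now take $\lambda>0$ and the inner electric field small and positive, with a constant $0<b<\bar\rho(r_0)$. The condition in Theorem \ref{spiral} (i) is open, so it persists. The modes with a given $m$ are the zeros of a determinant that is entire in $\alpha$ and continuous in $\lambda$ and in the background. At the Euler flow this determinant is $y'(r_1,\alpha)$ times a nonvanishing factor, so a growing mode persists by Hurwitz's theorem. Multiplying $\rho$ and $b$ by $\lambda$ and rescaling $A_0$ restores the normalization $\lambda=1$ of \cite{WYZ}.
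\end{remark}

\begin{thebibliography}{99}

\bibitem{BDX} M. Bae, B. Duan, C. Xie, Subsonic flow for the multidimensional Euler--Poisson system, Arch. Ration. Mech. Anal. 220 (2016), 155--191.

\bibitem{Bers} L. Bers, Mathematical Aspects of Subsonic and Transonic Gas Dynamics, Wiley, 1958.

\bibitem{BG} F. P. Bretherton, C. J. R. Garrett, Wavetrains in inhomogeneous moving media, Proc. Roy. Soc. London A 302 (1968), 529--554.

\bibitem{BM} E. G. Broadbent, D. W. Moore, Acoustic destabilization of vortices, Phil. Trans. Roy. Soc. London A 290 (1979), 353--371.

\bibitem{DR} M. Dafermos, I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, Comm. Pure Appl. Math. 62 (2009), 859--919.

\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, Nonlinear instability in an ideal fluid, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 187--209.

\bibitem{Fri} J. L. Friedman, Ergosphere instability, Comm. Math. Phys. 63 (1978), 243--255.

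\bibitem{Ika} M. Ikawa, Mixed problems for hyperbolic equations of second order, J. Math. Soc. Japan 20 (1968), 580--608.

\bibitem{Kan} A. Kantrowitz, The formation and stability of normal shock waves in channel flows, NACA Technical Note 1225, 1947.

\bibitem{KL} G. Keller, C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999), 141--152.

\bibitem{Kuo} Y. H. Kuo, On the stability of two-dimensional smooth transonic flows, J. Aeronaut. Sci. 18 (1951), 1--6.

\bibitem{Kuz} A. G. Kuz'min, Boundary Value Problems for Transonic Flow, Wiley, 2002.

\bibitem{Lig} M. J. Lighthill, The hodograph transformation in trans-sonic flow. III. Flow round a body, Proc. Roy. Soc. London A 191 (1947), 352--369.

\bibitem{LM} J.-L. Lions, E. Magenes, Non-Homogeneous Boundary Value Problems and Applications I, Springer, 1972.

\bibitem{Liu} T.-P. Liu, Nonlinear stability and instability of transonic flows through a nozzle, Comm. Math. Phys. 83 (1982), 243--260.

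\bibitem{LRXX} T. Luo, J. Rauch, C. Xie, Z. Xin, Stability of transonic shock solutions for one-dimensional Euler--Poisson equations, Arch. Ration. Mech. Anal. 202 (2011), 787--827.

\bibitem{Mor} C. S. Morawetz, On the non-existence of continuous transonic flows past profiles I, Comm. Pure Appl. Math. 9 (1956), 45--68; II, ibid. 10 (1957), 107--131.

\bibitem{Mos} G. Moschidis, A proof of Friedman's ergosphere instability for scalar waves, Comm. Math. Phys. 358 (2018), 437--520; arXiv:1608.02035.

\bibitem{NS} G. Y. Nieuwland, B. M. Spee, Transonic airfoils: recent developments in theory, experiment, and design, Annu. Rev. Fluid Mech. 5 (1973), 119--150.

\bibitem{OS} M. Ohnawa, M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.

\bibitem{OCC} L. A. Oliveira, V. Cardoso, L. C. B. Crispino, Ergoregion instability: the hydrodynamic vortex, arXiv:1405.4038.

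\bibitem{PP} J. C. B. Papaloizou, J. E. Pringle, The dynamical stability of differentially rotating discs with constant specific angular momentum, Mon. Not. Roy. Astron. Soc. 208 (1984), 721--750.

\bibitem{RXX} J. Rauch, C. Xie, Z. Xin, Global stability of steady transonic Euler shocks in quasi-one-dimensional nozzles, J. Math. Pures Appl. 99 (2013), 395--408.

\bibitem{Sch} S. Schochet, The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit, Comm. Math. Phys. 104 (1986), 49--75.

\bibitem{Sid} T. C. Sideris, Delayed singularity formation in 2D compressible flow, Amer. J. Math. 119 (1997), 371--422.

\bibitem{WX} C. Wang, Z. Xin, Smooth transonic flows of Meyer type in de Laval nozzles, Arch. Ration. Mech. Anal. 232 (2019), 1597--1647.

\bibitem{WXY} S. Weng, Z. Xin, H. Yuan, On some smooth symmetric transonic flows with nonzero angular velocity and vorticity, arXiv:2101.00450.

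\bibitem{WY} S. Weng, W. Yang, Three-dimensional smooth transonic spiral flows with nontrivial vorticity in annular cylinders, arXiv:2612.12721.

\bibitem{WYZ} S. Weng, W. Yang, N. Zhang, Smooth subsonic and transonic flows with nonzero angular velocity and vorticity to steady Euler--Poisson system in a concentric cylinder, arXiv:2308.10520.

\end{thebibliography}
\end{document}
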